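\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\s}{\mathfrak s}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Spinc}{\mathrm{Spin}^c}

\title{Boundary Dehn twists on definite fillings of Seifert homology 3-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the boundary Dehn twist on a positive-definite filling, with $b_1=0$, of any Seifert homology $3$-sphere other than $S^3$ has infinite order in the abelianization of the smooth mapping class group. The proof follows a family Dirac index along an equivariant computation sequence. We also show that $\pi_1\Diff(N)\to\pi_1\Homeo(N)$ has infinite cokernel for $N=\CP^2$, and for every closed simply connected definite $4$-manifold with $b_2>0$.
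\end{abstract}

\maketitle

\section{Introduction}

A circle action on the boundary of a compact $4$-manifold $X$ defines a \emph{boundary Dehn twist}, which rotates the slices of a collar through one full turn. If $X$ is simply connected and its boundary is a Seifert homology sphere, the twist is topologically isotopic to the identity, by Orson--Powell \cite{OP}. Konno--Mallick--Taniguchi \cite{KMT} showed that it is smoothly nontrivial on the simply connected positive-definite fillings of $\Sigma(2,3,6n+7)$, some of which are contractible. Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz \cite{KLMM} proved that it has infinite order on certain symplectic fillings and on a specific family of contractible fillings. This raises the problem of finding its order, in the mapping class group and in the abelianization, for an arbitrary Seifert homology sphere.

Kang, Park and Taniguchi \cite[Theorem~1.1]{KPT24} state that the twist has infinite order on every positive-definite filling with $b_1=0$; see also the survey \cite{Kon}. Their argument turns an isotopy from the twist to the identity into a bundle over all of $B\Z_p$ \cite[Proposition~3.5]{KPT24}, and then applies computations of Baraglia--Hekmati \cite{BH}. That proposition is false as stated, as we show in Appendix~\ref{app}. To our knowledge, the general infinite order statement has no other proof, and the question about the abelianization is not addressed in \cite{KPT24}.

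In this paper we settle both questions. Seifert homology spheres are oriented as boundaries of negative-definite plumbings, and we write $\MCG(X)=\pi_0\Diff(X,\partial X)$.

\begin{thm}\label{thm:main}
Let $Y_1,\dots,Y_r$ be Seifert homology $3$-spheres, none of which is $S^3$. Let $X$ be a compact connected oriented smooth $4$-manifold with
\[
\partial X=Y_1\sqcup\dots\sqcup Y_r,\qquad b_1(X)=b^-(X)=0.
\]
Then the boundary Dehn twists $t_1,\dots,t_r$ are linearly independent in the abelianization of $\MCG(X)$.
\end{thm}

The hypothesis on $b^-$ cannot be dropped, since the twist is trivial on the plumbing itself. A rational homology ball satisfies it with both orientations, so we obtain the following.

\begin{cor}\label{cor:ball}
Let $X$ be a smooth rational homology $4$-ball whose boundary is a Seifert homology sphere other than $S^3$. Then some homomorphism $\MCG(X)\to\Q$ is nonzero on the boundary Dehn twist. In particular, no nonzero power of the twist is a product of commutators and torsion elements. If $X$ is contractible, all these powers are exotic.
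\end{cor}

The main idea comes from the equivariant lattice homology of Kang, Park and Taniguchi \cite{KPT25}. They observe that, along N\'emethi's computation sequence \cite{Nem}, the equivariant Dirac index of the plumbing changes only at the central node, and that the $j$th central step carries the $j$th character of the Seifert action. We apply this to bundles over surfaces, where only the first Chern class of these characters is visible. Between two minima of N\'emethi's function $\tau$, that class is the area under the graph of $\tau$ (Theorem~\ref{thm:area}). Baraglia's family version of Donaldson's theorem \cite{Bar21,Bar23} forces this area to vanish if a power of the twist is a product of commutators. It remains to show that $\tau$ always rises between two of its global minima when the plumbing lattice is diagonal. We prove this by an elementary argument in Proposition~\ref{prop:gap}.

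The same index also detects loops of homeomorphisms of closed manifolds. Baraglia and Konno \cite{BK23} showed that $\pi_1\Diff\to\pi_1\Homeo$ is not surjective for the $K3$ surface, using a mod $2$ obstruction. We know of no earlier closed $4$-manifold for which the cokernel was shown to be infinite.

\begin{thm}\label{thm:loops}
Let $N$ be a closed simply connected smooth $4$-manifold with definite intersection form of rank $n$. Then the cokernel of
\[
\pi_1\Diff(N)\longrightarrow\pi_1\Homeo(N)
\]
has rank at least $n+\binom n3$. In particular, $\pi_1\Homeo(\CP^2)$ is infinite.
\end{thm}

Here the constraint on smooth loops is again Baraglia's, and we construct topological loops that violate it. Our methods say nothing about indefinite fillings, such as Milnor fibers.

\section{Background materials}

\subsection{Notations}\label{subsec:notation}

We use the following conventions.
\begin{itemize}
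\item $Y=\Sigma(a_1,\dots,a_\nu)$, where $\nu\ge3$ and $2\le a_1<\dots<a_\nu$ are pairwise coprime. We put $A=a_1\cdots a_\nu$. Up to orientation, these are all the Seifert homology spheres other than $S^3$.
\item $W$ is the negative-definite star-shaped plumbing bounded by $Y$. Its central node $v_0$ has weight $-e$. Its $l$th arm has weights $-k_1,\dots,-k_m\le-2$, read from the center, with $[k_1,\dots,k_m]=a_l/b_l$. These numbers satisfy
\begin{equation}\label{eq:euler}
e-\sum_{l=1}^\nu\frac{b_l}{a_l}=\frac1A.
\end{equation}
\item $S_v\subset W$ is the sphere at the node $v$. The lattice $L=H_2(W;\Z)$ is unimodular, and we identify it with $H^2(W;\Z)$. We write $m_0(x)$ for the coefficient of $v_0$ in $x\in L$.
\item $K\in L$ is defined by $K\cdot v=-2-v\cdot v$ for all nodes $v$, and $\chi(x)=-\frac12(K\cdot x+x\cdot x)$. Thus
\begin{equation}\label{eq:chi}
(K+2x)^2=K^2-8\chi(x),\qquad \chi(x+v)-\chi(x)=1-x\cdot v.
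\end{equation}
\item The Seifert action extends to $W$. It preserves each $S_v$, fixes $S_{v_0}$ pointwise, and rotates the normal planes of $S_{v_0}$ with weight one \cite[Section~2]{Orl}.
\end{itemize}

\subsection{Computation sequences}

For $j\in\Z$, put
\[
\tau(j)=\min\{\chi(x)\mid x\in L,\ m_0(x)=j\},\qquad \Delta(j)=\tau(j+1)-\tau(j).
\]
For $j\ge0$ the next lemma is due to N\'emethi \cite[Sections~9 and~11]{Nem}. We include a proof because we also use negative $j$.

\begin{lem}\label{lem:sequence}
There are vectors $x(j)\in L$, for $j\in\Z$, with the following properties.
\begin{enumerate}
\item $m_0(x(j))=j$ and $\chi(x(j))=\tau(j)$.
\item One can pass from $x(j)+v_0$ to $x(j+1)$ by adding non-central nodes one at a time, with $\chi$ equal to $\tau(j+1)$ throughout.
\item $\displaystyle\Delta(j)=1+ej-\sum_{l=1}^\nu\Bigl\lceil\frac{jb_l}{a_l}\Bigr\rceil$.
\end{enumerate}
\end{lem}

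\begin{proof}
Once the central coefficient $y_0=j$ is fixed, we can minimize $\chi$ on each arm separately. An arm with coefficients $y_1,\dots,y_m$ contributes
\[
\sum_{i=1}^m\bigl(\chi_i(y_i)-y_{i-1}y_i\bigr),\qquad \chi_i(z)=\tfrac12\bigl(k_iz^2-(k_i-2)z\bigr).
\]
Put $\theta_i=1/[k_i,\dots,k_m]\in(0,1)$ and $\theta_{m+1}=0$, so that $1/\theta_i=k_i-\theta_{i+1}$. Define $f_{m+1}=0$ and
\[
f_i(y)=\min_{z\in\Z}\bigl(\chi_i(z)-yz+f_{i+1}(z)\bigr).
\]
We claim that the minimum is attained exactly when
\begin{equation}\label{eq:min}
\lceil(y-1)\theta_i\rceil\le z\le\lceil y\theta_i\rceil,
\end{equation}
and that $f_i(y+1)-f_i(y)=-\lceil y\theta_i\rceil$. The second formula holds for $i=m+1$, and we argue by descending induction. Replacing $z$ by $z+1$ changes the function being minimized by
\[
k_iz+1-y-\lceil z\theta_{i+1}\rceil=1-y+\lfloor z/\theta_i\rfloor.
\]
This is negative exactly when $z<(y-1)\theta_i$, and positive exactly when $z\ge y\theta_i$. This gives \eqref{eq:min}. In particular $z=\lceil y\theta_i\rceil$ is a minimizer for both $y$ and $y+1$, and the claim follows.

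Define $x(j)$ by $y_i=\lceil y_{i-1}\theta_i\rceil$ on every arm. Then (1) holds. Since $0<\theta_i<1$, all coefficients of $x(j+1)-x(j)$ are $0$ or $1$. Starting from $x(j)+v_0$, make the required increases along each arm from the center outwards. At every stage each $y_i$ equals $\lceil y_{i-1}\theta_i\rceil$ or $\lceil(y_{i-1}-1)\theta_i\rceil$. By \eqref{eq:min}, every stage minimizes $\chi$ on $\{m_0=j+1\}$, which proves (2). Finally $\Delta(j)=1-x(j)\cdot v_0$ by \eqref{eq:chi}, and $\theta_1=b_l/a_l$ on the $l$th arm. This proves (3).
\end{proof}

\subsection{Families of definite $4$-manifolds}

Let $E\to B$ be an oriented smooth bundle over a closed connected oriented surface, whose fiber $N$ is a closed connected $4$-manifold. For $c\in H^2(E;\Q)$, put
\[
I(c)=\frac1{48}\bigl\langle c^3-c\,p_1(E),[E]\bigr\rangle .
\]
The vertical tangent bundle has the same rational $p_1$ as $E$. Hence, if $c$ is the first Chern class of a fiberwise $\Spinc$ structure, the family index theorem shows that $I(c)$ is the first Chern number of the Dirac index bundle over $B$.

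\begin{thm}[Baraglia \cite{Bar21,Bar23}]\label{thm:baraglia}
Suppose that $b_1(N)=b^+(N)=0$. Let $c$ be the first Chern class of a fiberwise $\Spinc$ structure on $E$, with $(c|_N)^2=-b_2(N)$. Then $I(c)=0$.
\end{thm}

\begin{proof}
We recall the short argument. Finite-dimensional approximation of the monopole map \cite{BF,BK22} gives a fiber-preserving $S^1$-map of sphere bundles
\[
f\colon(V\oplus\R^m)^+\longrightarrow(V'\oplus\R^m)^+.
\]
Here $V,V'$ are complex bundles over $B$ whose difference is the index bundle. Since $b_1(N)=b^+(N)=0$, the map $f$ is a fiberwise homotopy equivalence on $S^1$-fixed points. The hypothesis on $c$ says that $V$ and $V'$ have the same rank $d$. So $f$ pulls the equivariant Thom class back to an integer multiple of the equivariant Thom class. Restricting to the fixed points gives
\[
u^d+c_1(V')u^{d-1}=\beta\bigl(u^d+c_1(V)u^{d-1}\bigr)\in H^*(B;\Z)[u]
\]
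for some integer $\beta$. Thus $\beta=1$ and $c_1(V)=c_1(V')$.
\end{proof}

\begin{lem}\label{lem:extend}
If $b_1(N)=0$ and the monodromy of $E$ preserves the isomorphism class of a $\Spinc$ structure $\s$ on $N$, then $\s$ extends to a fiberwise $\Spinc$ structure on $E$.
\end{lem}

\begin{proof}
It extends over a disk in $B$. It also extends over the complement of the disk, which retracts to a graph. The two extensions agree on a fiber, so over the common circle they differ by an element of $H^1(N;\Z)\otimes H^1(S^1;\Z)=0$.
\end{proof}

\section{Family Dirac indices along the computation sequence}

In this section we assume that $E$ contains $P\times_{S^1}W$ as a subbundle, where $P\to B$ is a principal circle bundle of Euler number $k$. Each node $v$ gives a closed oriented $4$-dimensional submanifold
\[
\Sigma_v=P\times_{S^1}S_v\subset E.
\]
Let $\sigma_v\in H^2(E;\Z)$ be its Poincar\'e dual, and extend $v\mapsto\sigma_v$ to a linear map $\sigma\colon L\to H^2(E;\Z)$.

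\begin{lem}\label{lem:step}
For every $c\in H^2(E;\Q)$ and every node $v$,
\[
I(c+2\sigma_v)-I(c)=\tfrac18\bigl\langle(c+\sigma_v)^2,[\Sigma_v]\bigr\rangle.
\]
If $c$ restricts to $K+2x$ on $W$, then $c+\sigma_v$ has degree $-2\bigl(\chi(x+v)-\chi(x)\bigr)$ on $S_v$.
\end{lem}

\begin{proof}
We have
\[
48\bigl(I(c+2\sigma_v)-I(c)\bigr)=\bigl\langle 6c^2+12c\sigma_v+8\sigma_v^2-2p_1(E),[\Sigma_v]\bigr\rangle.
\]
On $\Sigma_v$ we have $p_1(E)=p_1(\Sigma_v)+\sigma_v^2$. An oriented $S^2$-bundle over a surface has signature zero, so $p_1(\Sigma_v)=0$, and the first formula follows. The degree on $S_v$ is $K\cdot v+2x\cdot v+v\cdot v=-2(1-x\cdot v)$, and we apply \eqref{eq:chi}.
\end{proof}

\begin{thm}\label{thm:area}
Let $j_1<j_2$ satisfy $\tau(j_1)=\tau(j_2)$. Let $c_1\in H^2(E;\Q)$ restrict to $K+2x(j_1)$ on $W$, and put $c_2=c_1+2\sigma\bigl(x(j_2)-x(j_1)\bigr)$. Then, up to a sign fixed by orientation conventions,
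\[
I(c_2)-I(c_1)=k\sum_{j=j_1}^{j_2}\bigl(\tau(j)-\tau(j_1)\bigr).
\]
\end{thm}

\begin{proof}
We pass from $c_1$ to $c_2$ along the sequence of Lemma~\ref{lem:sequence}, adding one class $2\sigma_v$ at a time. Write $c$ for the class just before a given step.

At a non-central step $\chi$ does not change, so $c+\sigma_v$ has degree zero on the fibers of $\Sigma_v\to B$. Its restriction to $\Sigma_v$ is therefore pulled back from $B$, and has square zero. By Lemma~\ref{lem:step}, such a step does not change $I$.

For the central steps, note that $\Sigma_{v_0}=B\times S_{v_0}$. Choose $q\in S_{v_0}$ lying on no other sphere. On $B\times\{q\}$, the class $\sigma_{v_0}$ has degree $k$, because the normal weight is one, and every other $\sigma_v$ has degree zero. Let $\beta$ be the degree of $c_1+\sigma_{v_0}$ on $B\times\{q\}$. At the step from $x(j)$ to $x(j)+v_0$, the class $c+\sigma_{v_0}$ has degree $\beta+2k(j-j_1)$ on $B\times\{q\}$ and degree $-2\Delta(j)$ on $S_{v_0}$. So this step changes $I$ by
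\[
-\tfrac12\Delta(j)\bigl(\beta+2k(j-j_1)\bigr).
\]
We sum over $j_1\le j<j_2$. The terms with $\beta$ cancel, since $\tau(j_1)=\tau(j_2)$. Summation by parts then gives
\[
I(c_2)-I(c_1)=-k\sum_{j=j_1}^{j_2-1}(j-j_1)\Delta(j)=k\sum_{j=j_1}^{j_2}\bigl(\tau(j)-\tau(j_1)\bigr).\qedhere
\]
\end{proof}

\begin{rem}
In \cite{KPT25}, the leaf of the graded root at position $j$ is labelled by $\sum_{0\le s<j}\Delta(s)[s]\in\Z[\Z_p]$. Theorem~\ref{thm:area} computes the difference of two such labels after each character $[s]$ is replaced by its first Chern number $ks$.
\end{rem}

\section{Boundary Dehn twists}

\subsection{The minima of $\tau$ for a diagonal lattice}

Let $J\subset\Z$ be the set on which $\tau$ attains its global minimum.

\begin{prop}\label{prop:gap}
If $L$ is diagonalizable over $\Z$, then $J$ is not an interval.
\end{prop}

\begin{proof}
Let $\varepsilon_1,\dots,\varepsilon_n$ be a basis of $L$ with $\varepsilon_i\cdot\varepsilon_j=-\delta_{ij}$, and put $w_i=m_0(\varepsilon_i)$. Choose the signs and the order so that $0\le w_1\le\dots\le w_n$.

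The vector $z=\sum w_i\varepsilon_i$ satisfies $z\cdot x=-m_0(x)$ for all $x$, so it is orthogonal to the arms. The component of $v_0$ orthogonal to the arms has square $-1/A$, by \eqref{eq:euler}. Hence $z$ is $A$ times this component, and
\[
w_1^2+\dots+w_n^2=A.
\]
By \eqref{eq:chi}, the vector $x$ minimizes $\chi$ exactly when $K+2x=\sum\pm\varepsilon_i$. So $J$ is a translate of the set of subset sums of $w_1,\dots,w_n$. (The coefficients $w_i$ were also used by Mark and Tosun \cite{MT}, to obstruct contact type embeddings.)

Suppose that $J$ is an interval, and put $\ell=w_1+\dots+w_n\ge1$. Then $\Delta$ vanishes at $\ell$ consecutive integers. We bound $\ell$ from both sides.

\smallskip
\noindent\textbf{Step 1: $3A\le\ell(\ell+2)$.}
Put $\ell_i=w_1+\dots+w_i$. Every integer from $0$ to $\ell$ is a subset sum, so $w_i\le\ell_{i-1}+1$ for all $i$. Therefore
\[
\ell_i(\ell_i+2)-\ell_{i-1}(\ell_{i-1}+2)=w_i(2\ell_{i-1}+2+w_i)\ge3w_i^2,
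\]
and we sum over $i$.

\smallskip
\noindent\textbf{Step 2: $e=1$.}
Since $1$ is a subset sum, some $\varepsilon_i$ has central coefficient $1$. An arm on which $\varepsilon_i$ has coefficients $y_1,\dots,y_m$ contributes to $-\varepsilon_i^2$ the amount
\[
\sum_{s=1}^mk_sy_s^2-2\sum_{s=1}^{m-1}y_sy_{s+1}-2y_1
\ \ge\ y_1^2+\sum_{s=1}^{m-1}(y_s-y_{s+1})^2+y_m^2-2y_1
\ \ge\ y_1^2+|y_1|-2y_1\ \ge\ 0.
\]
Hence $1=-\varepsilon_i^2\ge e$. On the other hand, $e>0$ by \eqref{eq:euler}.

\smallskip
\noindent\textbf{Step 3: $\ell\le a_1a_2$.}
By Step~2 and Lemma~\ref{lem:sequence},
\[
\Delta(j+1)-\Delta(j)=1-\sum_{l=1}^\nu\Bigl(\Bigl\lceil\frac{(j+1)b_l}{a_l}\Bigr\rceil-\Bigl\lceil\frac{jb_l}{a_l}\Bigr\rceil\Bigr).
\]
The $l$th summand is nonnegative, and it equals $1$ when $a_l$ divides $j$. So $\Delta(j+1)<\Delta(j)$ whenever $a_1a_2$ divides $j$. Thus $\Delta$ cannot vanish at $a_1a_2+1$ consecutive integers.

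\smallskip
\noindent\textbf{Step 4: if $\nu=3$, then $\ell+2\le a_1+a_2+a_3$.}
The sequence $\Delta$ is the sum of an affine function and three periodic functions, of periods $a_1,a_2,a_3$. It therefore satisfies the linear recurrence with characteristic polynomial
\[
(T-1)^2\prod_{l=1}^3(1+T+\dots+T^{a_l-1}).
\]
This polynomial has degree $a_1+a_2+a_3-1$ and nonzero constant term. If $\Delta$ vanished at that many consecutive integers, it would vanish identically. But $\Delta(0)=1$.

\smallskip
If $\nu=3$, Steps~3 and~4 give $\ell(\ell+2)<a_1a_2\cdot3a_3=3A$. If $\nu\ge4$, Step~3 gives
\[
\ell(\ell+2)\le3\ell^2\le3(a_1a_2)^2<3a_1a_2a_3a_4\le3A.
\]
In both cases this contradicts Step~1.
\end{proof}

\subsection{Bundles over surfaces}

\begin{thm}\label{thm:bundle}
Let $X$ be as in Theorem~\ref{thm:main}. Suppose that an oriented smooth $X$-bundle over a closed connected oriented surface $B$ has fiberwise boundary $\bigsqcup_iP_i\times_{S^1}Y_i$, where the $P_i$ are principal circle bundles. Then every $P_i$ has Euler number zero.
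\end{thm}

\begin{proof}
Let $W_i$ be the plumbing bounded by $Y_i$. Reverse the orientation of the fibers and glue in the bundles $P_i\times_{S^1}W_i$. This gives a smooth bundle $E\to B$ with closed fiber
\[
N=(-X)\cup W_1\cup\dots\cup W_r,\qquad b_1(N)=b^+(N)=0.
\]
By Donaldson's theorem \cite{Don}, the intersection form of $N$ is diagonal. Since the $Y_i$ are homology spheres, it is the orthogonal sum of the forms of the pieces. Each vector of square $-1$ lies in a single summand, so every summand is diagonal.

Fix $i$, and use the notation of Section~\ref{subsec:notation} for $W=W_i$. By Proposition~\ref{prop:gap} there are $j_1<j_2$ in $J$ with
\begin{equation}\label{eq:positive}
\sum_{j=j_1}^{j_2}\bigl(\tau(j)-\tau(j_1)\bigr)>0.
\end{equation}
Both $K+2x(j_1)$ and $K+2x(j_2)$ have square $-b_2(W)$. Choose a $\Spinc$ structure $\s$ on $N$ whose first Chern class has square $-b_2(N)$ and restricts to $K+2x(j_1)$ on $W$.

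Only finitely many $\Spinc$ structures on $N$ have this square. After passing to a finite cover of $B$, which multiplies the Euler number of $P_i$ by a positive integer, we may assume that the monodromy preserves $\s$. By Lemma~\ref{lem:extend}, $\s$ extends over $E$. Let $c_1$ be the first Chern class of an extension.

Twisting by the line bundle with first Chern class $\sigma\bigl(x(j_2)-x(j_1)\bigr)$ gives a second fiberwise $\Spinc$ structure. Its first Chern class is the class $c_2$ of Theorem~\ref{thm:area}, and it also has square $-b_2(N)$ on $N$. Theorem~\ref{thm:baraglia} gives $I(c_1)=I(c_2)=0$. By Theorem~\ref{thm:area} and \eqref{eq:positive}, the Euler number of $P_i$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $t=t_1^{k_1}\cdots t_r^{k_r}$ is a product of $g$ commutators in $\MCG(X)$. Then there is a smooth $X$-bundle, with structure group $\Diff(X,\partial X)$, over the genus $g$ surface with one boundary circle, which restricts on that circle to the mapping torus of $t$.

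Take collars $Y_i\times[0,1]$ with $Y_i\times\{0\}\subset\partial X$. Let $\rho\colon[0,1]\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ near $1$. For $u\in[0,1]$, define $\gamma_u$ on the $i$th collar by
\begin{equation}\label{eq:path}
\gamma_u(y,s)=\bigl(e^{2\pi\sqrt{-1}\,k_iu\rho(s)}\cdot y,\ s\bigr),
\end{equation}
and extend it by the identity. This is a path from the identity to $t$, through diffeomorphisms that act on each $Y_i$ by the Seifert action. Use it to extend the bundle over a disk. The result is a bundle as in Theorem~\ref{thm:bundle}, in which $P_i$ has clutching function $u\mapsto e^{2\pi\sqrt{-1}\,k_iu}$. Thus $P_i$ has Euler number $\pm k_i$, and $k_i=0$ for all $i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
Orient $X$ so that its boundary has our standard orientation. By Theorem~\ref{thm:main}, the twist is nonzero in $H_1(\MCG(X);\Q)$, so some linear functional is nonzero on it. For the last statement we use the following result \cite{OP}: a homeomorphism of a compact simply connected topological $4$-manifold with homology sphere boundary, which fixes the boundary and acts trivially on $H_2$, is isotopic to the identity rel boundary.
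\end{proof}

\subsection{An example: $\Sigma(2,3,13)$}

Here $e=1$ and
\[
\Delta(j)=1+j-\lceil j/2\rceil-\lceil j/3\rceil-\lceil 2j/13\rceil.
\]
The nonzero values for $-4\le j\le11$ are $\Delta(0)=\Delta(6)=1$ and $\Delta(1)=\Delta(7)=-1$, and
\[
J=\{-4,\dots,0\}\cup\{2,\dots,6\}\cup\{8,\dots,12\}.
\]
This is a translate of the set of subset sums of $(1,1,2,6,6)$, whose squares add up to $A=78$. With $j_1=0$ and $j_2=2$, the area in \eqref{eq:positive} is $1$.

\section{Nonsmoothable loops of homeomorphisms}

Let $N$ be as in Theorem~\ref{thm:loops}, oriented so that it is negative-definite. By Donaldson's theorem, $H^2(N;\Z)$ has a basis with $\varepsilon_i\cdot\varepsilon_j=-\delta_{ij}$. For $s\in\{\pm1\}^n$, put $c_s=\sum s_i\varepsilon_i$.

\subsection{The index of a loop}

A loop $\gamma$ in $\Homeo(N)$ determines a topological bundle $E_\gamma\to S^2$. Rational Pontryagin classes are defined for topological manifolds, so the definition of $I$ makes sense on $E_\gamma$. Since $H^1(N)=0$, the class $c_s$ extends to a class $\widetilde c_s\in H^2(E_\gamma;\Q)$. We put
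\[
I_\gamma(s)=I(\widetilde c_s).
\]
Changing the extension by $\lambda$ times the class of the base changes $48I$ by $\lambda\bigl(3c_s^2-p_1(N)\bigr)$. This is zero, because $c_s^2=-n$ and $p_1(N)=-3n$. So $I_\gamma$ is a well-defined function on $\{\pm1\}^n$.

\begin{lem}\label{lem:loops}
The map $\gamma\mapsto I_\gamma$ is a homomorphism, and it vanishes on the image of $\pi_1\Diff(N)$. If some $I_\gamma$ contains a monomial $s_{i_1}\cdots s_{i_d}$, with distinct indices, with nonzero coefficient, then the $\Q$-span of all the $I_\gamma$ contains every such monomial of degree $d$.
\end{lem}

\begin{proof}
The bundles $E_\gamma$, $E_\delta$ and $E_{\gamma\delta}$ are pulled back from one bundle over $S^2\vee S^2$. The class $c_s$ extends over its total space, and $p_1$ may be taken to be that of the vertical tangent microbundle. This gives additivity. Vanishing on smooth loops follows from Lemma~\ref{lem:extend} and Theorem~\ref{thm:baraglia}.

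Every signed permutation of the $\varepsilon_i$ is induced by a homeomorphism \cite{Fre}, and we can conjugate loops by it. So the span is invariant under signed permutations of the $s_i$. The sign changes separate the monomials, and the permutations act transitively on those of a given degree.
\end{proof}

\subsection{Loops from Seifert actions}\label{subsec:construction}

Let $V$ be a compact simply connected smooth $4$-manifold with intersection form $m\langle-1\rangle$, where $1\le m\le n$. Suppose that $V$ has a circle action with isolated interior fixed points, and that $\partial V$ is a homology sphere with Rokhlin invariant zero.

Let $C$ be a contractible topological $4$-manifold bounded by $-\partial V$ \cite{Fre}, and put $Z=C\,\#\,(n-m)\overline{\CP}{}^2$. The Kirby--Siebenmann invariant of $V\cup Z$ equals the Rokhlin invariant of $\partial V$, so it vanishes. Hence $V\cup Z$ is homeomorphic to $N$ \cite{Fre,FQ}. We choose the basis so that $\varepsilon_1,\dots,\varepsilon_m$ come from $V$.

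Rotate $V$ once, damping the rotation in a collar of $\partial Z$ as in \eqref{eq:path}. This path ends at the boundary Dehn twist of $Z$, which is topologically isotopic to the identity rel $\partial Z$ \cite{OP}. Concatenating the two paths gives a loop $\gamma$. The bundle $E_\gamma$ contains $P\times_{S^1}V$, where $P$ is the Hopf bundle, and the rest of it is a $Z$-bundle.

We can write $\widetilde c_s$ as a sum of two classes supported in the interiors of these two subbundles. Therefore
\[
I_\gamma(s)=F(s_1\varepsilon_1+\dots+s_m\varepsilon_m)+G(s_{m+1},\dots,s_n),
\]
where $F$ depends only on the action on $V$.

We compute $F$ by localization \cite{AB}. A class $c\in H^2(V,\partial V;\Q)$ has a unique equivariant lift. Let $c_q\in\Q$ be its restriction to a fixed point $q$, and let $(\alpha_q,\beta_q)$ be the tangent weights at $q$. Then
\begin{equation}\label{eq:loc}
\sum_q\frac{c_q}{\alpha_q\beta_q}=0,\qquad
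c\cdot c'=\sum_q\frac{c_qc'_q}{\alpha_q\beta_q},\qquad
F(c)=\pm\frac1{48}\sum_q\frac{c_q^3-c_q(\alpha_q^2+\beta_q^2)}{\alpha_q\beta_q},
\end{equation}
with a sign that does not depend on $c$.

Our two examples start from the action on $B^4\subset\C^2$ with coprime weights $(a,b)$. A free orbit in $S^3$ is the torus knot $T_{a,b}$, and nearby orbits give it the framing $ab$. The action extends linearly over a $2$-handle attached along such an orbit with framing $ab-h$, and the new fixed point has weights $(-1,h)$.

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
By Lemma~\ref{lem:loops}, it suffices to find a loop for which $s_1$ has nonzero coefficient when $n\ge1$, and a loop for which $s_1s_2s_3$ has nonzero coefficient when $n\ge3$.

\smallskip
\noindent\textbf{The linear term.}
Let $V$ be the trace of $(-1)$-surgery on $T_{2,7}$. This knot has Arf invariant zero, so $\partial V$ has Rokhlin invariant zero. The two fixed points have weights $(2,7)$ and $(-1,15)$. By the first two formulas in \eqref{eq:loc}, the generator $\varepsilon_1$ restricts to $\pm(14,15)$. Hence
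\[
F(s_1\varepsilon_1)=\pm\frac{(196-53)-(225-226)}{48}\,s_1=\pm3s_1 .
\]

\smallskip
\noindent\textbf{The cubic term.}
Start from $B^4$ with weights $(1,2)$. Attach $2$-handles along two free orbits with framings $-3$ and $-2$. The orbits bound smooth invariant disks in $B^4$, so we obtain invariant spheres $S_1$ and $S_2$. At the center of the second handle, plumb a sphere $S_3$ of square $-2$ to $S_2$, and extend the action linearly. The resulting manifold $V$ has four fixed points, with weights
\[
(1,2),\qquad(-1,5),\qquad(-1,4),\qquad(-4,7).
\]
The equivariant dual of an invariant sphere restricts to the normal weight at the fixed points on the sphere, and to zero at the others. Thus
\[
S_1=(2,5,0,0),\qquad S_2=(2,0,4,0),\qquad S_3=(0,0,-1,7).
\]
Consider the basis
\[
\varepsilon_1=S_1+S_2=(4,5,4,0),\quad
\varepsilon_2=S_1+S_2+S_3=(4,5,3,7),\quad
\varepsilon_3=S_1+2S_2+S_3=(6,5,7,7).
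\]
By \eqref{eq:loc}, it satisfies $\varepsilon_i\cdot\varepsilon_j=-\delta_{ij}$. So $\partial V$ is a homology sphere. Its exceptional orbits have orders $2$, $5$ and $7$, so it is $\pm\Sigma(2,5,7)$. This manifold bounds a smooth contractible $4$-manifold \cite{AK}, and so it has Rokhlin invariant zero. Finally, the coefficient of $s_1s_2s_3$ in $F$ is
\[
\pm\frac6{48}\Bigl(\frac{4\cdot4\cdot6}{2}-\frac{5\cdot5\cdot5}{5}-\frac{4\cdot3\cdot7}{4}\Bigr)=\pm\frac14\ne0.\qedhere
\]
\end{proof}

\begin{rem}
The first example can be checked against Theorem~\ref{thm:area}. Its boundary is $\Sigma(2,7,15)$, for which $\tau-\min\tau$ takes the values $0,1,1,2,1,1,0$ at $j=28,\dots,34$. The area is $6$, which equals $|F(\varepsilon_1)-F(-\varepsilon_1)|$.
\end{rem}

\appendix

\section{A trivial Dehn twist need not give a bundle over $B\Z_p$}\label{app}

Let $X$ be a compact smooth $4$-manifold whose boundary $Y$ has a circle action. Suppose that the boundary Dehn twist is isotopic to the identity rel boundary. Then \cite[Proposition~3.5]{KPT24} asserts that the Borel construction of the $\Z_p$-action on $Y$ extends to a smooth $X$-bundle over $B\Z_p$ with trivial monodromy. We give a counterexample. It is not used elsewhere in this paper.

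\begin{prop}
Let $X=T^4\smallsetminus\operatorname{int}B^4$, with the Hopf action on $\partial X=S^3$. The boundary Dehn twist is isotopic to the identity rel boundary. However, for no prime $p$ does the Borel construction of the $\Z_p$-action on $S^3$ extend to an $X$-bundle over $B\Z_p$ whose monodromy is trivial on $H^1(X;\Z)$.
\end{prop}

\begin{proof}
The Hopf circle lies in the simply connected group of unit quaternions, so the twist is trivial.

Suppose that an extension exists, and restrict it to the lens space $M=S^5/\Z_p$. Let $\lambda\to M$ be the standard flat line bundle, and fill in the boundary with the ball bundle of $\lambda\oplus\lambda$. We obtain a $T^4$-bundle $\pi\colon E\to M$ with a section $M_0$ whose normal bundle is $\lambda\oplus\lambda$. Its Euler class is $c_1(\lambda)^2$, which generates $H^4(M;\Z)\cong\Z_p$.

Since the monodromy is trivial on $H^1$, the Serre spectral sequence gives $H^1(E,M_0;\Z)\cong H^1(T^4;\Z)$. So there is a map $a\colon E\to T^4$ that is constant on $M_0$ and is a homotopy equivalence on each fiber. Then $(\pi,a)\colon E\to M\times T^4$ is a homotopy equivalence of closed oriented manifolds, and it carries $M_0$ onto $M\times\{\mathrm{pt}\}$. It follows that the Poincar\'e dual of $M_0$ is the pullback by $a$ of a generator of $H^4(T^4;\Z)$. This class restricts to zero on $M_0$. But the restriction is the Euler class of the normal bundle, which is a contradiction.
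\end{proof}

For odd $p$, the same proof applies to the action with weights $(1,2)$. Its loop is nontrivial in $\pi_1\Diff(S^3)$, and its twist has order at most two. The argument in \cite{KPT24} treats the simplices of $B\Z_p$ of dimension at most three and asserts that the higher ones can be handled in the same way, whereas the obstruction above lies in degree four. The example does not contradict \cite[Theorem~1.1]{KPT24} itself, which follows from Theorem~\ref{thm:main}.

\begin{thebibliography}{KLMM}

\bibitem[AB]{AB} M.~F. Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology \textbf{23} (1984), 1--28.

\bibitem[AK]{AK} S.~Akbulut and R.~Kirby, \emph{Mazur manifolds}, Michigan Math. J. \textbf{26} (1979), 259--284.

\bibitem[Bar21]{Bar21} D.~Baraglia, \emph{Constraints on families of smooth 4-manifolds from Bauer--Furuta invariants}, Algebr. Geom. Topol. \textbf{21} (2021), 317--349.

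\bibitem[Bar23]{Bar23} D.~Baraglia, \emph{Tautological classes of definite 4-manifolds}, Geom. Topol. \textbf{27} (2023), 641--698.

\bibitem[BF]{BF} S.~Bauer and M.~Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants: I}, Invent. Math. \textbf{155} (2004), 1--19.

\bibitem[BH]{BH} D.~Baraglia and P.~Hekmati, \emph{Brieskorn spheres, cyclic group actions and the Milnor conjecture}, J. Topol. \textbf{17} (2024).

\bibitem[BK22]{BK22} D.~Baraglia and H.~Konno, \emph{On the Bauer--Furuta and Seiberg--Witten invariants of families of 4-manifolds}, J. Topol. \textbf{15} (2022), 505--586.

\bibitem[BK23]{BK23} D.~Baraglia and H.~Konno, \emph{A note on the Nielsen realization problem for $K3$ surfaces}, Proc. Amer. Math. Soc. \textbf{151} (2023), 4079--4087.

\bibitem[Don]{Don} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

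\bibitem[FQ]{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[Fre]{Fre} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[KLMM]{KLMM} H.~Konno, J.~Lin, A.~Mukherjee and J.~Mu\~noz-Ech\'aniz, \emph{On four-dimensional Dehn twists and Milnor fibrations}, arXiv:2409.11961.

\bibitem[KMT]{KMT} H.~Konno, A.~Mallick and M.~Taniguchi, \emph{Exotic Dehn twists on 4-manifolds}, arXiv:2306.08607.

\bibitem[Kon]{Kon} H.~Konno, \emph{Diffeomorphism groups and gauge theory for families}, arXiv:2604.15087.

\bibitem[KPT24]{KPT24} S.~Kang, J.~Park and M.~Taniguchi, \emph{Exotic Dehn twists and homotopy coherent group actions}, arXiv:2409.11806. Our references are to the arXiv version.

\bibitem[KPT25]{KPT25} S.~Kang, J.~Park and M.~Taniguchi, \emph{Equivariant lattice homology for Seifert homology 3-spheres}, arXiv preprint, 2025.

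\bibitem[MT]{MT} T.~E. Mark and B.~Tosun, \emph{On contact type hypersurfaces in 4-space}, Invent. Math. \textbf{228} (2022), 493--534.

\bibitem[Nem]{Nem} A.~N\'emethi, \emph{On the Ozsv\'ath--Szab\'o invariant of negative definite plumbed 3-manifolds}, Geom. Topol. \textbf{9} (2005), 991--1042.

\bibitem[OP]{OP} P.~Orson and M.~Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, arXiv:2207.05986.

\bibitem[Orl]{Orl} P.~Orlik, \emph{Seifert manifolds}, Lecture Notes in Mathematics 291, Springer, 1972.

\end{thebibliography}

\end{document}
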